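\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\im}{{\rm i}}
\newcommand{\hH}{\widehat H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Dispersive estimates on $d$-dimensional lattices]{Dispersive estimates for quasi-periodic operators on $d$-dimensional lattices with typical hopping}
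\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the operator
$$(H_\theta q)_n=\sum_{m\in\Z^d}\widehat W_m\,q_{n+m}+V(\theta+\omega n)q_n,\qquad n\in\Z^d,\quad d\ge2,$$
with $V$ real-analytic and $\omega$ in a set of full measure. The hopping is that of the discrete Laplacian plus a Gaussian correction, which may be exponentially smaller than $V$. For small $V$ we prove that, with high probability and uniformly in $\theta$,
$$\|e^{-\im tH_\theta}\phi\|_{\ell^\infty}\le K\langle t\rangle^{-\kappa}\|\phi\|_{\ell^1}\qquad\text{for every }\ \kappa<\max\Big\{\frac{d-1}3,\ \frac d2-\sqrt{\frac d2}\Big\}.$$
For $V=2\lambda\cos\theta$ the estimate holds for all $0<|\lambda|<1$ and almost every small analytic correction.

The method also applies to one-dimensional Schr\"odinger operators with $d$ frequencies. For almost every analytic potential, the integrated density of states and the Lyapunov exponent are of class $C^a$, for all $a<d/2$, wherever the Lyapunov exponent is positive. The exponent $d/2$ is optimal.
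\end{abstract}

\maketitle

\section{Introduction and main results}

Let $d\ge2$, $b\ge1$ and $\T=\R/2\pi\Z$. We are interested in the time evolution generated on $\ell^2(\Z^d)$ by
\begin{equation}\label{op}
(H_\theta q)_n=\sum_{m\in\Z^d}\widehat W_m\,q_{n+m}+V(\theta+\omega n)q_n,\qquad\theta\in\T^b.
\end{equation}
Here $\omega$ is a real $b\times d$ matrix and $V:\T^b\to\R$ is analytic. The $\widehat W_m$ are the Fourier coefficients of a smooth function $W:\T^d\to\R$, the dispersion relation. The usual Schr\"odinger operator corresponds to
$$W_\Delta(x)=-2(\cos x_1+\dots+\cos x_d).$$

For $W=W_\Delta$ and $V=0$, the $\ell^1$-$\ell^\infty$ norm of the propagator decays as $\langle t\rangle^{-d/3}$, where $\langle t\rangle=\sqrt{1+t^2}$; see \cite{SK}. In dimension one, Bambusi and Zhao \cite{BZ} obtained the rate $t^{-1/3}$, up to a subpolynomial factor, for small analytic quasi-periodic potentials. Periodic and limit-periodic potentials are treated in \cite{DFY,BDFY}, and related Fourier decay results are in \cite{Le,WZ}. All these works on non-zero potentials are one-dimensional.

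For $d\ge2$, spectral information on \eqref{op} comes by duality from the localization theory of \cite{B07,JLS}; see \cite{KPS} for operators on $\R^d$. We know of no earlier dispersive estimate for a non-separable quasi-periodic operator. The obstacle is that many Bloch waves can resonate at once, and no bound is available on how flat the resulting band functions can be.

In this paper we prove polynomial decay in every dimension $d\ge2$ for \emph{typical} dispersion relations. Fix $0<\sigma<d/b$ and $0<\eta\le1$, and put
\begin{equation}\label{G}
W=W_0+\eta G,\qquad G(x)=\sum_{n\in\Z^d}e^{-|n|^\sigma}\big(\zeta_n\cos(n\cdot x)+\zeta_n'\sin(n\cdot x)\big).
\end{equation}
Here $W_0$ is real-analytic and the $\zeta_n,\zeta_n'$ are independent standard Gaussian variables. Throughout, $|\cdot|$ is the maximum norm, and $|\cdot|_{\T}$ is the corresponding distance to $0$ on a torus. The hopping in \eqref{op} remains translation invariant. If $b<d$ one can take $\sigma=1$, so that it decays exponentially.

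For a row vector $k\in\Z^b$ we have $k\omega\in\R^d$. Let $\cD(k_1,\dots,k_{2d+1})$ be the determinant whose $j$-th row is
$$\big(1,\ e^{\im(k_j\omega)_1},\ e^{-\im(k_j\omega)_1},\dots,e^{\im(k_j\omega)_d},\ e^{-\im(k_j\omega)_d}\big).$$

\begin{definition}
We call $\omega$ \emph{Diophantine} if it has the following three properties.
\begin{itemize}
\item[(D1)] $\inf_{k\ne0}|k|^\tau|k\omega|_\T>0$ for every $\tau>b/d$.
\item[(D2)] $\inf_{n\ne0}|n|^\tau|\omega n|_\T>0$ for every $\tau>d/b$.
\item[(D3)] For some $c,\tau'>0$, one has $|\cD(k_1,\dots,k_{2d+1})|\ge c(\max_j|k_j|)^{-\tau'}$ whenever the $k_j$ are distinct.
\end{itemize}
\end{definition}

Almost every $\omega$ is Diophantine (Appendix \ref{appA}), and we fix such an $\omega$ from now on. We write $|V|_r=\sup_{|\Im\theta|<r}|V(\theta)|$ and set
\begin{equation}\label{kappa}
e_\nu=\nu d-\frac{\nu(\nu-1)}2,\qquad\kappa_d=\max_{1\le\nu\le d}\frac{e_\nu-1}{2\nu+2}\ \ge\ \max\Big\{\frac{d-1}3,\ \frac d2-\sqrt{\frac d2}\Big\}.
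\end{equation}
The two lower bounds come from $\nu=2$ and $\nu=\lceil\sqrt{2d}\,\rceil-1$.

\begin{Theorem}\label{T1}
Let $W_0=W_\Delta$ and $r>0$. There are $\varepsilon_*,c>0$, depending on $\omega,\sigma,r$, such that if
$$|V|_r\le\varepsilon<\varepsilon_*,\qquad\exp(-\varepsilon^{-c})\le\eta\le\varepsilon,$$
then the following holds with probability at least $1-\exp(-\varepsilon^{-c})$. For every $\kappa<\kappa_d$ there is $K$ such that
\begin{equation}\label{disp}
\|e^{-\im tH_\theta}\phi\|_{\ell^\infty}\le K\langle t\rangle^{-\kappa}\|\phi\|_{\ell^1},\qquad\forall\ \theta\in\T^b,\ t\in\R,\ \phi\in\ell^1(\Z^d).
\end{equation}
\end{Theorem}

The constant $K$ depends on the sample of $G$. No exponent larger than $d/2$ is possible, since half of the mass of $e^{-\im tH_\theta}\delta_0$ stays in $|n|\le C\langle t\rangle$. So $\kappa_d$ is optimal to leading order in $d$. It exceeds the free exponent $d/3$ for $d\ge11$.

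For the cosine potential neither smallness of $V$ nor a lower bound on $\eta$ is needed. Let $b=1$ and $V(\theta)=2\lambda\cos\theta$ with $\lambda\ne0$. The dual of $H_\theta$ is then the one-dimensional Schr\"odinger operator with $d$ frequencies
\begin{equation}\label{schr}
(\hH(x)u)_k=\lambda(u_{k+1}+u_{k-1})+W(x+k\omega)u_k,\qquad k\in\Z,\quad x\in\T^d.
\end{equation}
We denote its spectrum by $\Sigma$, its integrated density of states by $\cN$ and its Lyapunov exponent by $\cL$. For analytic $W$ the function $\cL$ is continuous \cite{B05}, so $\{\cL>0\}$ is open.

\begin{Theorem}\label{T2}
Let $b=1$, $\sigma=1$ and $V=2\lambda\cos\theta$ with $\lambda\neq0$. Let $W_0$ be any real-analytic function and $0<\eta\le1$. Almost surely, for every $\chi\in C_c^\infty(\{\cL>0\})$ and every $\kappa<\kappa_d$ there is $K$ such that
$$\|\chi(H_\theta)e^{-\im tH_\theta}\phi\|_{\ell^\infty}\le K\langle t\rangle^{-\kappa}\|\phi\|_{\ell^1},\qquad\forall\ \theta\in\T,\ t\in\R,\ \phi\in\ell^1(\Z^d).$$
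\end{Theorem}

\begin{corollary}\label{C1}
In Theorem \ref{T2} take $W_0=W_\Delta$ and $0<|\lambda|<1$. There is $\varepsilon_*>0$, independent of $\eta$, such that \eqref{disp} holds for all $\kappa<\kappa_d$, almost surely on the event $|\eta G|_{1/(2d)}<\varepsilon_*$.
\end{corollary}

Our third result concerns \eqref{schr} itself. Goldstein and Schlag \cite{GS} proved that, where $\cL>0$, the function $\cN$ is H\"older continuous in the case of one frequency. For several frequencies they obtained the weaker modulus of continuity $\exp(-|\log|E-E'||^c)$. To our knowledge H\"older continuity has remained open for $d\ge2$, even at large coupling, where the spectrum is generically an interval \cite{GSV}. We determine the optimal regularity for typical analytic potentials.

\begin{Theorem}\label{T3}
Under the assumptions of Theorem \ref{T2}, almost surely $\cN$ and $\cL$ are locally of class $C^a$ on $\{\cL>0\}$ for every $a<d/2$. If $\cL(\inf\Sigma)>0$, then $\cN$ is not of class $C^a$ near $\inf\Sigma$ for any $a>d/2$.
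\end{Theorem}

Thus, on $\{\cL>0\}$, the function $\cN$ is H\"older continuous of every order less than $1$ for $d=2$, and the density of states is continuous for $d\ge3$.

Strichartz estimates follow from \eqref{disp} by \cite{KT}. We also obtain scattering for
\begin{equation}\label{nls}
\im\dot q_n=(H_\theta q)_n\pm|q_n|^{p-1}q_n,\qquad n\in\Z^d.
\end{equation}

\begin{corollary}\label{C2}
Let $p>1$ satisfy $\frac{p(p-1)}{p+1}>\frac6{2d-1}$; this includes the cubic equation for all $d\ge3$. In the setting of Theorem \ref{T1} or of Corollary \ref{C1}, and with the same probability, there is $\delta_*>0$ with the following property. If $\|q(0)\|_{\ell^{(p+1)/p}}<\delta_*$, then the solution of \eqref{nls} lies in $L^p(\R;\ell^{p+1})$, and $e^{\im tH_\theta}q(t)$ converges in $\ell^2$ as $t\to\pm\infty$.
\end{corollary}

We stress what is not proved. The case $\eta=0$, that of the exact Laplacian, is not covered. The correction has infinite range and is Hermitian rather than real. If $b\ge d$ it decays only subexponentially. We do not claim that $\kappa_d$ is optimal for a given $d$.

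\medskip
\noindent{\it Scheme of the proofs.} Duality expresses the kernel of $e^{-\im tH_\theta}$ through integrals over $x\in\T^d$ of matrix elements of $e^{-\im t\hH(x)}$. The dual operator $\hH(x)$ acts on $\ell^2(\Z^b)$ and has potential $W(x+k\omega)$. We show that, up to time $T$, only the sites $|k|\le N$ matter, with $N$ a suitable power of $\log T$.

The points $x+k\omega$, $|k|\le N$, are separated by about $N^{-b/d}$. Hence a trigonometric polynomial of degree about $N^{b/d}$ can have prescribed jets at all of them. The Gaussian function $G$ contains such a polynomial with an independent random coefficient of size about $\exp(-N^{\sigma b/d})$. Since $\sigma b/d<1$, we can arrange that this size is $T^{-o(1)}$.

In this way, locally in $x$, the \emph{same} random quadratic form is added to all the diagonal entries of $\hH(x)$. It is a multiple of the identity, so it factors out of the propagator. What remains is a scalar oscillatory integral with a random phase and a bounded amplitude. The operator is never diagonalized, and nothing needs to be known about its band functions.

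Varying the sampling function in order to control resonances is an idea of Chan \cite{Cha} and Chulaevsky \cite{Chu}, who used it for localization with non-analytic potentials. Our induction on scales is a variant of that of von Dreifus and Klein \cite{DrK}, and we pass from resolvents to dynamics in the spirit of \cite{JL}. Estimating moments of Fourier transforms with Gaussian phases goes back to Kahane \cite{Ka}.

\smallskip
Section \ref{S2} contains the duality formula and the decomposition of $G$. Section \ref{S3} reduces the problem to a finite box, and Section \ref{S4} estimates the oscillatory integral. The dispersive estimates are proved in Section \ref{S5}, and Theorem \ref{T3} and Corollary \ref{C2} in Section \ref{S6}. Two arithmetic facts are proved in the appendices.

\section{Preliminaries on the dual operator and the Gaussian function}\label{S2}

We fix exponents such that
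\begin{equation}\label{exps}
\tau>\frac bd,\qquad\sigma\tau<\beta_0<\beta<\beta_1<1,\qquad1<A<\frac\beta{\beta_0},\qquad\frac A{\beta_1}<\alpha<\frac1{\beta_0}.
\end{equation}
This is possible because $\sigma b/d<1$. In the setting of Theorem \ref{T2} we have $\sigma b/d=1/d$, and we require in addition that $\beta_1<\beta_2$, where $\beta_2>1/d$ is given by Lemma \ref{count}. We write $B(k,L)=\{k'\in\Z^b:|k'-k|\le L\}$, and $dx$ is the normalized measure on $\T^d$.

\subsection{Duality}
For $x\in\T^d$ let
$$(\hH(x)u)_k=W(x+k\omega)u_k+\sum_{l\in\Z^b}\widehat V_lu_{k-l},\qquad k\in\Z^b.$$
Recall that $|\widehat V_l|\le|V|_re^{-r|l|}$. We denote by $\hH_\Lambda(x)$ the restriction to $\Lambda\subset\Z^b$, and extend functions of $\hH_\Lambda(x)$ by zero outside $\Lambda$. Translating the lattice by $k$ amounts to replacing $x$ by $x+k\omega$; we refer to this as covariance. All iterated commutators of $\hH(x)$ with the position operators are bounded, uniformly in $x$. Hence, for every integer $J\ge0$,
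\begin{equation}\label{ball}
\big\||k|^Je^{-\im t\hH(x)}\delta_0\big\|_{\ell^2}\le C_J\langle t\rangle^J.
\end{equation}

For $\chi\in C_c^\infty(\R)$ put $\chi_t(E)=\chi(E)e^{-\im tE}$, and write $\chi(E)=\int\check\chi(s)e^{-\im sE}ds$. Then
\begin{equation}\label{dual}
\chi_t(H_\theta)(n,n')=\sum_{k\in\Z^b}e^{\im k\cdot(\theta+\omega n)}\int_{\T^d}e^{\im(n-n')\cdot x}\,\chi_t(\hH(x))(k,0)\,dx.
\end{equation}
Indeed, the bounded map $\Psi_x:\ell^1(\Z^b)\to\ell^\infty(\Z^d)$ given by
$$(\Psi_xu)_n=\sum_ku_ke^{\im k\cdot\theta}e^{\im(x+k\omega)\cdot n}$$
satisfies $H_\theta\Psi_x=\Psi_x\hH(x)$, and $\delta_{n'}=\int e^{-\im n'\cdot x}\Psi_x\delta_0\,dx$. This gives \eqref{dual} with $e^{-\im tE}$ in place of $\chi_t(E)$. We then integrate against $\check\chi$, which is allowed by \eqref{ball}.

\subsection{Splitting off a part of $G$}
By a \emph{splitting along $f_1,\dots,f_p$ of size $\mu$} we mean an identity in law
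$$G=G'+\mu(\xi_1f_1+\dots+\xi_pf_p),$$
where the $f_j$ are deterministic real functions and the $\xi_j$ are standard Gaussian variables, independent of each other and of $G'$.

\begin{Lemma}\label{split}
Let $x\in\T^d$ and $\mu=\exp(-N^{\beta_0})$. The following hold for all large $N$, uniformly in $x$.
\begin{itemize}
\item[(i)] Given $\Lambda_1,\dots,\Lambda_{d+2}\subset B(0,N)$, there is a splitting of size $\mu$ with $f_j(x+k\omega)=\mathbf 1_{\Lambda_j}(k)$ for $|k|\le N$.
\item[(ii)] Fix $J\ge1$ and real polynomials $P_1,\dots,P_p$ on $\R^d$. There is a splitting of size $\mu$ with
$$|f_j(x+h+k\omega)-P_j(h)|\le N^C|h|^J\qquad\text{for }|k|\le N,\ |h|\le1.$$
Here $C$ and the threshold for $N$ depend on $J$ and on the $P_j$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $\Lambda=B(0,N)$ and $y_k=x+k\omega$. By (D1), the points $y_k$, $k\in\Lambda$, are at mutual distance at least $s=cN^{-\tau}$. Take $D_0=\lceil2\pi/s\rceil$ and the least integer $\ell$ with $4^\ell\ge2|\Lambda|$, and set
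$$F(y)=\prod_{l=1}^d\Big(\frac{\sin(D_0y_l/2)}{D_0\sin(y_l/2)}\Big)^{2\ell}.$$
This is a trigonometric polynomial of degree at most $D=CN^\tau\log N$ in each variable. It satisfies $0\le F\le1$, $F(0)=1$, and $F(y)\le4^{-\ell}$ for $|y|_\T\ge s$. So the matrix $(F(y_k-y_{k'}))_{k,k'\in\Lambda}$ is diagonally dominant, and its inverse has absolute row sums at most $2$. Taking linear combinations of the translates $F(\cdot-y_{k'})$, we get real trigonometric polynomials $g_k$ of degree at most $D$ with
$$g_k(y_{k'})=\delta_{kk'},\qquad\|g_k\|_\infty\le2.$$

For (i) take $f_j=\sum_{k\in\Lambda_j}g_k$.

For (ii) choose fixed real trigonometric polynomials $\widetilde P_j$ with $\widetilde P_j(h)=P_j(h)+O(|h|^J)$. Let $\pi_J(u)=1-(1-u^J)^J$ and
$$f_j(y)=\sum_{k\in\Lambda}\pi_J(g_k(y))\,\widetilde P_j(y-y_k).$$
Bernstein's inequality gives $|g_k(y_{k'}+h)-\delta_{kk'}|\le CD|h|$. Therefore $|\pi_J(g_k(y_{k'}+h))-\delta_{kk'}|\le C(D|h|)^J$, and the estimate in (ii) follows.

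In both cases $f_j$ has degree at most $CD$ and $\|f_j\|_\infty\le CN^b$. Thus $f_j$ is the value of the series in \eqref{G} at a finitely supported coefficient vector $\mathbf f_j$, with
$$\|\mathbf f_j\|_{\ell^2}\le CN^be^{(CD)^\sigma}.$$
Since $\sigma\tau<\beta_0$, we have $\mu^2\sum_j\|\mathbf f_j\|^2\le1$ for large $N$. Then $\mathrm{Id}-\mu^2\sum_j\mathbf f_j\otimes\mathbf f_j$ is non-negative. Let $G'$ be the series in \eqref{G} with centered Gaussian coefficients having this covariance.
\end{proof}

We shall also use the bound $\PP(\|G\|_{C^1}>L)\le Ce^{-L}$. It holds because $\EE\exp\|G\|_{C^1}<\infty$, as one sees by bounding the series term by term.

\section{Reduction to a finite box}\label{S3}

\subsection{Resonant and singular sites}

\begin{definition}
Let $L\ge1$ be an integer. A site $k$ is \emph{$L$-resonant} at $(x,E)$ if, for some integer $0\le R\le L$, the spectrum of $\hH_{B(k,R)}(x)$ is within $e^{-L^\beta}$ of $E$.

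Let $0<\gamma\le r/2$ and $z\in\C$. A site $k$ is \emph{$(L,\gamma)$-regular} at $(x,z)$ if $|u_k|\le1$ for every sequence $u$ such that
$$(\hH(x)-z)u=0\ \text{ on }B(k,L),\qquad|u_{k'}|\le e^{\gamma\max(L,|k'-k|)}\ \text{ for all }k'\in\Z^b.$$
Otherwise it is \emph{$(L,\gamma)$-singular}.
\end{definition}

Let $\cG_L$ be the following event: for every $(x,E)\in\T^d\times\R$, the $L$-resonant sites of $B(0,L^A)$ can be covered by $d+1$ sets of diameter at most $4L$.

\begin{Lemma}\label{wegner}
For all large $L$ we have $\PP(\cG_L^c)\le\eta^{-d-2}e^{-L^\beta/2}$. The threshold for $L$ depends on $V$ only through an upper bound for $\|V\|_\infty$, and does not depend on $\eta$.
\end{Lemma}

\begin{proof}
Put $\delta=e^{-L^\beta}$, $N=2L^A$ and $\mu=\exp(-N^{\beta_0})$. If $\cG_L$ fails, then for some $(x,E)$ there are $d+2$ resonant sites in $B(0,L^A)$ at mutual distance greater than $2L$. So there are disjoint cubes $\Lambda_1,\dots,\Lambda_{d+2}\subset B(0,N)$ such that each $\hH_{\Lambda_j}(x)$ has an eigenvalue within $\delta$ of $E$.

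Suppose that $\|G\|_{C^1}\le L$. Then these matrices have norm and Lipschitz constant in $x$ at most $CL$. After replacing $\delta$ by $2\delta$, we may therefore take $(x,E)$ in a deterministic set of at most $(CL/\delta)^{d+1}$ points. There are at most $N^C$ choices of the cubes.

Fix $(x,E)$ and the cubes, and apply Lemma \ref{split}(i). Then $\hH_{\Lambda_j}(x)=\hH'_{\Lambda_j}(x)+\eta\mu\xi_j\mathrm{Id}$, where $\hH'$ is built from $G'$. Conditionally on $G'$, the $d+2$ resonances are independent, and each has probability at most $CN^b\delta/(\eta\mu)$. Hence
$$\PP(\cG_L^c)\le Ce^{-L}+N^C(\eta\mu)^{-d-2}\delta.$$
This proves the lemma, because $A\beta_0<\beta<1$.
\end{proof}

The next lemma is deterministic. Its constant depends only on $b$, $r$ and an upper bound for $|V|_r$.

\begin{Lemma}\label{cross}
Let $L,m\ge1$ and $R\ge100mL$ be integers, and put $\gamma'=\gamma/(64m)$. Suppose that the sites of $B(0,R)$ which are $(L,\gamma)$-singular at $(x,z)$ can be covered by $m$ sets of diameter at most $4L$. Then there is an integer $0\le R'\le R$ with the following property. If $(\hH(x)-z)u=0$ on $B(0,R)$ and $|u_k|\le e^{\gamma'\max(R,|k|)}$ for all $k$, then
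$$|u_0|\le CR^{b/2}\,\|(\hH_{B(0,R')}(x)-z)^{-1}\|\,e^{-\gamma'R}.$$
\end{Lemma}

\begin{proof}
Let $w=\lfloor R/(8m+4)\rfloor$, so that $w\ge R/(16m)\ge6L$. The $2m+1$ shells $\{(2i-2)w<|k|<2iw\}$, $1\le i\le2m+1$, lie in $B(0,R/2)$. Each of the $m$ sets meets at most two of them. So one shell, say $\mathcal S=\{||k|-R'|<w\}$, contains only regular sites. Define
$$\varphi(k)=\gamma'\max(R,|k|)-\frac\gamma2\big(w-||k|-R'|\big)_+.$$
This function is Lipschitz with constant $3\gamma/4$.

We claim that $|u|\le e^\varphi$. This holds outside $\mathcal S$ by assumption. If $S=\sup|u|e^{-\varphi}>1$, the supremum is therefore attained at some $k\in\mathcal S$. For every $k'$,
$$|u_{k'}|\le Se^{\varphi(k)}e^{3\gamma|k-k'|/4}\le Se^{\varphi(k)}e^{-\gamma L/4}e^{\gamma\max(L,|k-k'|)}.$$
Since $k$ is regular and $B(k,L)\subset B(0,R)$, we get $|u_k|\le Se^{\varphi(k)}e^{-\gamma L/4}$. This is a contradiction, and the claim follows.

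Now let $\Lambda=B(0,R')$, $k\in\Lambda$ and $k'\notin\Lambda$. As $0<|k'|-R'\le|k-k'|$, we have
$$\varphi(k')\le\gamma'R-\frac{\gamma w}2+\gamma|k-k'|\le-\gamma'R+\frac r2|k-k'|.$$
The equation then gives
$$\big|\big((\hH_\Lambda(x)-z)u|_\Lambda\big)_k\big|=\Big|\sum_{k'\notin\Lambda}\widehat V_{k-k'}u_{k'}\Big|\le Ce^{-\gamma'R}.$$
It remains to apply the resolvent of $\hH_\Lambda(x)$.
\end{proof}

\subsection{Induction on scales}
We say that a compact set $I\subset\R$ is \emph{sparse at scale $L_1$} if there are integers $L_0,m_0\ge1$ and numbers $y_0>0$, $0<\gamma_0\le r/2$ with the following two properties. First,
$$L_1\ge100m_0L_0,\qquad\gamma_0L_1\ge64m_0L_1^{\beta_1}.$$
Second, for all $x\in\T^d$ and all $z\in I+\im[-y_0,y_0]$, at most $m_0$ sites of $B(0,L_1)$ are $(L_0,\gamma_0)$-singular.

For $T\ge3$ we set
$$N_T=\lfloor(\log T)^\alpha\rfloor,\qquad\Lambda_T=B(0,N_T).$$

\begin{Proposition}\label{red}
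There is $L_*$, depending only on $b,d,r$, the exponents \eqref{exps} and an upper bound for $|V|_r$, with the following property. Suppose that $I$ is sparse at a scale $L_1\ge L_*$ and that $\cG_L$ holds for all $L\ge L_1$. Put $L_{j+1}=\lfloor L_j^A\rfloor$ for $j\ge1$.
\begin{itemize}
\item[(a)] For every $j\ge1$ there is $\gamma_j\ge L_j^{\beta_1-1}$ such that, for all $x$ and all $z\in I+\im[-y_0,y_0]$, every site which is $(L_j,\gamma_j)$-singular at $(x,z)$ is $L_j$-resonant at $(x,\Re z)$.
\item[(b)] Let $\chi\in C_c^\infty(\R)$ be supported in $I$. There is $C$ such that, for all $x$, all $T\ge3$ and all $|t|\le2T$,
$$\big\|\big(\chi_t(\hH(x))-\chi_t(\hH_{\Lambda_T}(x))\big)\delta_0\big\|_{\ell^1}\le CT^{-d}.$$
\end{itemize}
\end{Proposition}

\begin{proof}
(a) Put $m_j=d+1$ for $j\ge1$, and $\gamma_{j+1}=\gamma_j/(64m_j)$ for $j\ge0$. By assumption $\gamma_1L_1\ge L_1^{\beta_1}$. If $L_*$ is large, induction gives $\gamma_jL_j\ge L_j^{\beta_1}$ and $L_{j+1}\ge100m_jL_j$ for all $j\ge1$.

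We prove by induction the following statement, for all $x$ and $z$ as in (a):
\begin{itemize}
\item[$(P_j)$] the $(L_j,\gamma_j)$-singular sites of $B(0,L_{j+1})$ can be covered by $m_j$ sets of diameter at most $4L_j$.
\end{itemize}
The statement $(P_0)$ holds by assumption. Assume $(P_j)$, put $R=L_{j+1}$, and suppose that $0$ is not $R$-resonant at $(x,\Re z)$. The bound in Lemma \ref{cross} is then at most $CR^{b/2}\exp(R^\beta-R^{\beta_1})\le1$. So $0$ is $(R,\gamma_{j+1})$-regular. By covariance this proves (a) for $j+1$. Together with $\cG_R$ it gives $(P_{j+1})$.

(b) We may assume that $T$ is large. Let $j$ be the largest index with $L_j\le N_T$. Then $\gamma_jL_j\ge N_T^{\beta_1/A}$. Since $\alpha\beta_1/A>1$, the number $e^{-\gamma_jL_j}$ is $O(T^{-J})$ for every $J$.

For $z=E\pm\im/T$ with $E\in I$, put
$$\mathcal R(z)=(\hH(x)-z)^{-1}-(\hH_{\Lambda_T}(x)-z)^{-1}.$$
For any $k$, the sequence $u=\mathcal R(z)\delta_k$ is bounded by $2T$ and solves $(\hH(x)-z)u=0$ on $\Lambda_T$. Apply Lemma \ref{cross} to $u/(2T)$ with $R=L_j$, using $(P_{j-1})$ and the trivial bound $T$ for the resolvent. We obtain
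\begin{equation}\label{Rz}
|\mathcal R(\bar z)(k,0)|=|\mathcal R(z)(0,k)|\le C_JT^{-J}\qquad\text{for all }k\text{ and }J.
\end{equation}

Let $\widetilde\chi(E+\im y)=\sum_{l\le J}\chi^{(l)}(E)(\im y)^l/l!$, so that $|\bar\partial\widetilde\chi|\le C|y|^J$. Apply the Cauchy--Pompeiu formula to $\widetilde\chi(z)e^{-\im tz}$ on the strip $|\Im z|\le1/T$, where $|e^{-\im tz}|\le e^2$. For any self-adjoint operator, the area term has norm $O(T^{-J})$. The difference of the boundary terms for our two operators is controlled by \eqref{Rz}. Hence every entry of the vector in (b) is $O(T^{-J})$.

We use this for $|k|\le T^2$. For $|k|>T^2$ the finite-volume term vanishes, while \eqref{ball} and the Cauchy--Schwarz inequality give
$$\sum_{|k|>T^2}|\chi_t(\hH(x))(k,0)|\le CT^{b-J}.$$
Taking $J\ge2b+d$ completes the proof.
\end{proof}

\subsection{The first scale}

\begin{Lemma}\label{init1}
In the setting of Theorem \ref{T1}, let $c_1=1/(4\tau')$. If $\varepsilon$ is small and $\|G\|_\infty\le\varepsilon^{-1/2}$, then every compact set is sparse at scale $L_1=\lfloor\varepsilon^{-c_1}\rfloor$.
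\end{Lemma}

\begin{proof}
Take $L_0=1$, $\gamma_0=r/2$ and $m_0=2d$. If $|W(x+k\omega)-z|\ge\varepsilon^{1/2}$, then $k$ is regular. Indeed, for $u$ as in the definition, the equation at $k$ gives
$$|u_k|\le\varepsilon^{1/2}\sum_le^{-r|l|+r\max(1,|l|)/2}\le1.$$
Since $|W-W_\Delta|\le\varepsilon^{1/2}$, every singular site satisfies $|W_\Delta(x+k\omega)-\Re z|\le2\varepsilon^{1/2}$.

Suppose that $B(0,L_1)$ contains $2d+1$ singular sites. The matrix defining the corresponding determinant $\cD$ then maps the vector
$$(\Re z,\ e^{\im x_1},\ e^{-\im x_1},\dots,e^{\im x_d},\ e^{-\im x_d}),$$
whose norm is at least $1$, to a vector of norm $O(\varepsilon^{1/2})$. Hence $|\cD|\le C\varepsilon^{1/2}$. But (D3) gives $|\cD|\ge c\varepsilon^{1/4}$, which is impossible for small $\varepsilon$.
\end{proof}

\begin{Lemma}\label{init2}
Let $b=1$, $V=2\lambda\cos\theta$, and let $W$ be real-analytic. Let $I\subset\{\cL>0\}$ be compact and take $r=\min_I\cL$. Then $I$ is sparse at every sufficiently large scale.
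\end{Lemma}

\begin{proof}
Let $M_\ell(x,z)\in SL(2,\C)$ be the transfer matrix of \eqref{schr} over the sites $1,\dots,\ell$, and let $\cL_\ell(E)=\ell^{-1}\int\log\|M_\ell(x,E)\|dx$. We use the large deviation theorem of \cite{BG,GS}, which applies by (D2). It states that there is $c>0$ such that, for $E\in I$ and large $\ell$,
$$\mathrm{mes}\big\{x:\ |\ell^{-1}\log\|M_\ell(x,E)\|-\cL_\ell(E)|>\ell^{-c}\big\}\le e^{-\ell^c}.$$
Since $\cL$ is continuous, Dini's theorem shows that $\cL_\ell\to\cL$ uniformly on $I$ along powers of $2$.

Let $\ell$ be a large power of $2$, and put $M_+=M_\ell(x,z)$ and $M_-=M_\ell(x-\ell\omega,z)$. For $z=E\in I$ and $x$ outside a set of measure $3e^{-\ell^c}$, the inequalities
\begin{equation}\label{tm}
\|M_+M_-\|\ge e^{(2\cL(E)-\epsilon)\ell},\qquad\|M_\pm\|\le e^{(\cL(E)+\epsilon)\ell}
\end{equation}
hold with $\epsilon=r/20$.

We pass to a semi-algebraic set in the usual way. Truncate the Fourier series of $W$ at order $\ell^3$, and replace the exponentials $e^{\im n\cdot x}$ by Taylor polynomials on $[0,2\pi]^d$. This approximates $M_\pm$ within $e^{-\ell^2}$ by matrices of polynomials in $x$ of degree at most $\ell^{C_0}$, with $C_0$ absolute. Let $\cB_E\subset[0,2\pi]^d$ be the set where these matrices violate \eqref{tm} with $\epsilon=r/10$ and Hilbert--Schmidt norms. Then $\cB_E$ is semi-algebraic, of complexity at most $\ell^{C_1}$ with $C_1=C_1(d)$, and of measure at most $3e^{-\ell^c}$. For $x\notin\cB_E$ and $|z-E|\le y_0:=e^{-\ell^2}$, the true matrices satisfy \eqref{tm} with $\epsilon=3r/20$.

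For such $x$ and $z$ the site $0$ is $(\ell,r/2)$-regular. To see this, let $v\in\C^2$ be a unit vector. Inserting between $M_+$ and $M_-$ the orthogonal projections onto $v$ and its complement, and using $\det M_-=1$, we find
$$\|M_+M_-\|\le\|M_+v\|\,\|M_-\|+\|M_+\|\,\|M_-^{-1}v\|.$$
Let $u$ be as in the definition of regularity, and take $v$ proportional to $(u_1,u_0)$. Then
$$|u_0|\le Ce^{-(\cL(E)-3r/10)\ell}e^{r(\ell+1)/2}\le1.$$

Now let $L_1$ be large, and let $\epsilon_0$ be as in Lemma \ref{count}. Choose $L_0=\ell$ to be the largest power of $2$ with $\ell^{C_1}\le L_1^{\epsilon_0}$ and $\ell\le L_1^{1/d}$. Then $3e^{-\ell^c}\le L_1^{-3}$. By Lemma \ref{count} and covariance, at most $m_0=\lfloor L_1^{1-\beta_2}\rfloor$ sites of $B(0,L_1)$ are singular. With $\gamma_0=r/2$, the two inequalities in the definition of sparseness hold because $\beta_2>1/d$ and $\beta_2>\beta_1$.
\end{proof}

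\section{An oscillatory integral on the torus}\label{S4}

For $k\in\Lambda_T$ and $m\in\Z^d$ let
$$I_{T,k}(t,m)=\int_{\T^d}e^{\im m\cdot x}\,e^{-\im t\hH_{\Lambda_T}(x)}(k,0)\,dx,\qquad\cJ_T(t)=\sum_{k\in\Lambda_T}\sup_m|I_{T,k}(t,m)|.$$
The following lemma is the main estimate of the paper. It uses neither smallness of $V$ nor any result of Section \ref{S3}.

\begin{Lemma}\label{main}
Let $\epsilon>0$ and $1\le\nu\le d$. There is $C$ such that, for $T\ge3$ and $T/2\le|t|\le3T$,
$$\EE\,\cJ_T(t)^{2\nu+2}\le CT^{-e_\nu+\epsilon},\qquad\EE\,|I_{T,0}(t,0)|^2\le CT^{-d+\epsilon}.$$
\end{Lemma}

We first treat scalar phases. Let $Q$ be the random symmetric $d\times d$ matrix with density proportional to $e^{-\mathrm{tr}\,Q^2/2}$, and let $\xi$ be a standard Gaussian vector in $\R^d$.

\begin{Lemma}\label{scalar}
Let $a:\R^d\to\C$ be measurable and supported in $|h|\le1/(d+1)$, with $|a|\le1$. For $|s|\ge2$ and $1\le\nu\le d$,
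\begin{align}
\EE\sum_{m\in\Z^d}\Big|\int e^{\im m\cdot h-\im s\,h\cdot Qh}a(h)\,dh\Big|^{2\nu+2}&\le C|s|^{-e_\nu}(\log|s|)^d,\label{quad}\\
\EE\,\Big|\int e^{-\im s\,\xi\cdot h}a(h)\,dh\Big|^2&\le C|s|^{-d}.\label{lin}
\end{align}
The constant depends only on $d$.
\end{Lemma}

\begin{proof}
The left side of \eqref{lin} is at most $\iint|a(h)a(h')|e^{-s^2\|h-h'\|^2/2}dh\,dh'$, where $\|\cdot\|$ is the Euclidean norm. This gives \eqref{lin}.

For \eqref{quad} put $F(h)=e^{-\im s\,h\cdot Qh}a(h)$ and $n=\nu+1$. The $n$-fold convolution $F^{*n}$ is supported in $[-1,1]^d$. By Parseval's identity, the sum over $m$ equals $(2\pi)^d\|F^{*n}\|_{L^2}^2$. This is an integral, over the subspace $h_1+\dots+h_n=h_1'+\dots+h_n'$, of
$$\prod_ja(h_j)\overline{a(h_j')}\ \exp\Big(-\im s\sum_j\big(h_j\cdot Qh_j-h_j'\cdot Qh_j'\big)\Big).$$
The exponential has positive expectation, since $Q$ is centered Gaussian. So the expectation of $\|F^{*n}\|^2_{L^2}$ does not decrease if $a$ is replaced by the majorant $e^{1-\|h\|^2}$.

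For this amplitude the Fourier transform is explicit. Let $\rho_1,\dots,\rho_d$ be the eigenvalues of $Q$. In a basis of eigenvectors,
$$|\widehat F(y)|=C\prod_{j=1}^d(1+s^2\rho_j^2)^{-1/4}\exp\Big(-\frac{y_j^2}{4(1+s^2\rho_j^2)}\Big).$$
By Plancherel's theorem,
$$\|F^{*n}\|_{L^2}^2=C\int|\widehat F|^{2n}=C'\prod_j(1+s^2\rho_j^2)^{-\nu/2}.$$

The joint density of the eigenvalues is proportional to $\prod_{i<j}|\rho_i-\rho_j|\prod_je^{-\rho_j^2/2}$. By symmetry we may assume $|\rho_1|\le\dots\le|\rho_d|$, and then $\prod_{i<j}|\rho_i-\rho_j|\le C\prod_j|\rho_j|^{j-1}$. So the left side of \eqref{quad} is at most
$$C\prod_{j=1}^d\int_\R\frac{|\rho|^{j-1}e^{-\rho^2/2}}{(1+s^2\rho^2)^{\nu/2}}\,d\rho\le C\prod_{j=1}^d\big(|s|^{-\min(j,\nu)}\log|s|\big).$$
Finally, $\sum_{j=1}^d\min(j,\nu)=e_\nu$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{main}]
We may assume that $T$ is large. Let $\delta>0$ be small, and divide $\T^d$ into $\lceil T^\delta\rceil^d$ equal cubes. Fix one of them, with center $x_0$, and fix $k\in\Lambda_T$.

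Apply Lemma \ref{split}(ii) at $x_0$, with $N=N_T$ and $J>(d+2)/\delta$. As polynomials $P_j$ take the monomials $h_i^2$ and $\sqrt2\,h_ih_l$, $i<l$. Then $\sum_j\xi_jP_j(h)=h\cdot Qh$, with $Q$ as in Lemma \ref{scalar}. Since $\alpha\beta_0<1$, the size of the splitting is
$$\mu=\exp(-N_T^{\beta_0})=T^{-o(1)}.$$
For $x_0+h$ in the cube we get, in operator norm,
$$\hH_{\Lambda_T}(x_0+h)=\hH'_{\Lambda_T}(x_0+h)+\eta\mu\,(h\cdot Qh)\,\mathrm{Id}+O\big(T^{-d-1}\|Q\|\big).$$
Here $\hH'$ is built from $G'$, and so is independent of $Q$. The three operators are self-adjoint, and the second term is scalar. Duhamel's formula therefore gives
$$e^{-\im t\hH_{\Lambda_T}(x_0+h)}(k,0)=e^{-\im t\eta\mu\,h\cdot Qh}\,e^{-\im t\hH'_{\Lambda_T}(x_0+h)}(k,0)+O\big(T^{-d}\|Q\|\big).$$

Condition on $G'$. The last matrix element, restricted to the cube, is then a fixed function $a(h)$ with $|a|\le1$. We apply \eqref{quad} with $s=t\eta\mu$, for which $|s|=T^{1-o(1)}$. Let $X$ be the supremum over $m$ of the modulus of the contribution of this cube to $I_{T,k}(t,m)$. Since $e_\nu\le d(2\nu+2)$, we obtain
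$$\EE X^{2\nu+2}\le CT^{-e_\nu+\delta}.$$
There are at most $CT^{(d+1)\delta}$ pairs consisting of a cube and a site $k$. Minkowski's inequality gives the first bound of the lemma if $\delta$ is small enough.

The second bound is proved in the same way, with $P_j(h)=h_j$ and with \eqref{lin} in place of \eqref{quad}.
\end{proof}

\section{Proof of the dispersive estimates}\label{S5}

Integrate the bounds of Lemma \ref{main} in $t$, and apply Markov's inequality and the Borel--Cantelli lemma along $T=4,8,16,\dots$. We find that almost surely, for every $\epsilon>0$ and $1\le\nu\le d$, there is $C$ such that for all these $T$
\begin{equation}\label{as}
\begin{split}
\int_{T/2\le|t|\le3T}\cJ_T(t)^{2\nu+2}\,dt&\le CT^{1-e_\nu+\epsilon},\\
\int_{T/2\le|t|\le3T}|I_{T,0}(t,0)|^2\,dt&\le CT^{1-d+\epsilon}.
\end{split}
\end{equation}

\begin{Lemma}\label{final}
Suppose that \eqref{as} holds and that $\chi$ satisfies the conclusion of Proposition \ref{red}(b). Put $\cK(t)=\sup_\theta\|\chi_t(H_\theta)\|_{\ell^1\to\ell^\infty}$. Then, for $T=4,8,16,\dots$,
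\begin{equation}\label{avg}
\int_{T\le|t|\le2T}\cK(t)^{2\nu+2}\,dt\le CT^{1-e_\nu+\epsilon}.
\end{equation}
Moreover $\cK(t)\le K\langle t\rangle^{-\kappa}$ for every $\kappa<\kappa_d$.
\end{Lemma}

\begin{proof}
By \eqref{dual} and Proposition \ref{red}(b), for $T\le|t|\le2T$ we have
$$\cK(t)\le\int|\check\chi(s)|\,\cJ_T(t+s)\,ds+CT^{-d}.$$
Since $\cJ_T\le|\Lambda_T|$ and $\check\chi$ is a Schwartz function, the range $|s|>T/2$ contributes $O(T^{-d})$. Now \eqref{avg} follows from \eqref{as} and Minkowski's inequality.

The operators $H_\theta$ are uniformly bounded on $\ell^1$. Hence $\cK(t)\le C\cK(t')$ whenever $|t-t'|\le1$. So \eqref{avg} gives $\cK(t)^{2\nu+2}\le C|t|^{1-e_\nu+\epsilon}$ for $|t|\ge4$. As $\cK\le\|\chi\|_\infty$, the last assertion follows from the definition \eqref{kappa}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $L_1=\lfloor\varepsilon^{-c_1}\rfloor$ as in Lemma \ref{init1}, and fix $0<c<\min(c_1\beta,1/2)$. Consider the event that $\|G\|_\infty\le\varepsilon^{-1/2}$ and that $\cG_L$ holds for all $L\ge L_1$. By Lemma \ref{wegner}, for small $\varepsilon$ its complement has probability at most
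$$Ce^{-\varepsilon^{-1/2}}+e^{(d+2)\varepsilon^{-c}}\sum_{L\ge L_1}e^{-L^\beta/2}\le\exp(-\varepsilon^{-c}).$$
On this event, Proposition \ref{red} applies to every compact set, by Lemma \ref{init1}. Choose $\chi$ equal to $1$ on an interval containing the spectra of all the $H_\theta$, and apply Lemma \ref{final}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Almost surely $W$ is analytic and \eqref{as} holds. By Lemma \ref{wegner} and the Borel--Cantelli lemma, almost surely $\cG_L$ also holds for all large $L$. Fix such a sample, and let $\chi\in C_c^\infty(\{\cL>0\})$. By Lemma \ref{init2}, the support of $\chi$ is sparse at every large scale. So Proposition \ref{red} applies, and Lemma \ref{final} gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
For $W=W_\Delta$, Herman's subharmonicity argument \cite{He} in the variable $e^{\im x_1}$ gives $\cL(E)\ge\log(1/|\lambda|)>0$ for all $E$. For frequencies satisfying (D2), the Lyapunov exponent depends continuously on the cocycle in the analytic norm \cite{DK}. It is also positive for large $|E|$, uniformly for bounded $W$. Hence $\cL>0$ on $\R$ whenever $|W-W_\Delta|_{1/(2d)}$ is small enough. Apply Theorem \ref{T2} with $\chi=1$ on the spectrum.
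\end{proof}

\section{Proof of Theorem \ref{T3} and Corollary \ref{C2}}\label{S6}

\begin{proof}[Proof of Theorem \ref{T3}]
Fix a sample as in the proof of Theorem \ref{T2}.

\smallskip
{\bf Step 1. Regularity.} Let $\chi\in C_c^\infty(\{\cL>0\})$. By Proposition \ref{red}(b), for $T\le|t|\le2T$,
$$\int e^{-\im tE}\chi(E)\,d\cN(E)=\int_{\T^d}\chi_t(\hH(x))(0,0)\,dx=\int\check\chi(s)I_{T,0}(t+s,0)\,ds+O(T^{-d}).$$
By the second line of \eqref{as}, the square of the modulus of this function has integral at most $CT^{1-d+\epsilon}$ over $T\le|t|\le2T$. Summing over dyadic $T$, we see that $\chi\,d\cN$ has a density in the Sobolev space $H^s(\R)$ for every $s<(d-1)/2$. So $\cN$ is locally in $H^{s+1}\subset C^{s+1/2}$ on $\{\cL>0\}$.

The Thouless formula reads $\cL(E)=\int\log|E-E'|\,d\cN(E')-\log|\lambda|$. On an interval where $\chi=1$, it shows that $\cL'$ is a smooth function plus a multiple of the Hilbert transform of the density of $\chi\,d\cN$. So $\cL$ has the same local regularity.

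\smallskip
{\bf Step 2. Optimality.} Let $E_0=\inf\Sigma$, and let $I\subset\{\cL>0\}$ be a compact neighborhood of $E_0$. Take $L_j,\gamma_j$ from Proposition \ref{red} with $j$ large, and put $\delta=e^{-L_j^\beta}$.

Fix $x$. The energies admitting a non-zero polynomially bounded solution are dense in $\Sigma$. Choose such an energy $E\in[E_0,E_0+\delta]$, with solution $u$. Let $k$ maximize $|u_k|e^{-\gamma_j|k|/2}$. Then, for all $k'$,
$$|u_{k'}|\le|u_k|\,e^{-\gamma_jL_j/2}\,e^{\gamma_j\max(L_j,|k'-k|)}.$$
So $k$ is singular, and hence $L_j$-resonant by Proposition \ref{red}(a). This gives an interval $\Lambda$ with $|\Lambda|\le2L_j+1$ such that $\hH_\Lambda(x)$ has an eigenvalue at most $E_0+2\delta$.

Let $x_0$ minimize the lowest eigenvalue of $\hH_\Lambda(\cdot)$, and let $v$ be a corresponding unit eigenvector. The function $f(x)=\langle v,\hH_\Lambda(x)v\rangle$ attains its minimum at $x_0$, and its second derivatives are bounded independently of $j$. Hence $f(x)\le E_0+C\delta$ for $|x-x_0|\le\delta^{1/2}$.

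Translates of $\Lambda$ by multiples of $|\Lambda|+1$ are not coupled to each other by $\hH(x)$. Using the translates of $v$ as trial functions, the min-max principle and an average over $x$ give
$$\cN(E_0+C\delta)\ge\frac{c\,\delta^{d/2}}{|\Lambda|+1}\ge\frac{c'\,\delta^{d/2}}{|\log\delta|^{1/\beta}}.$$
Now let $j\to\infty$. Since $\cN$ vanishes to the left of $E_0$, it cannot be of class $C^a$ near $E_0$ for any $a>d/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Here $\chi=1$ on the spectrum, so $\cK\le1$. By \eqref{avg} with $\nu=2$ and H\"older's inequality, $\int_\R\cK^s\,dt<\infty$ for every $s>6/(2d-1)$. Interpolation with the conservation of the $\ell^2$ norm gives
$$\|e^{-\im tH_\theta}\|_{\ell^{(p+1)/p}\to\ell^{p+1}}\le g(t):=\cK(t)^{\frac{p-1}{p+1}}.$$
The assumption on $p$ implies that $g\in L^p(\R)$.

The solution of \eqref{nls} is global in $\ell^2$, because the nonlinearity is locally Lipschitz and the norm is conserved. Put $X(T)=\|q\|_{L^p([-T,T];\ell^{p+1})}$. We have $\||q|^p\|_{\ell^{(p+1)/p}}=\|q\|^p_{\ell^{p+1}}$. So Duhamel's formula and Young's inequality give
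$$X(T)\le\|g\|_{L^p}\big(\|q(0)\|_{\ell^{(p+1)/p}}+X(T)^p\big).$$
The function $X$ is continuous and $X(0)=0$. Hence it stays bounded if the initial datum is small.

Finally, $\||q|^p\|_{\ell^2}\le\|q\|^p_{\ell^{p+1}}$ is integrable in time. So the derivative of $e^{\im tH_\theta}q(t)$ is in $L^1(\R;\ell^2)$, and the limits exist.
\end{proof}

\appendix

\section{Diophantine matrices}\label{appA}

Conditions (D1) and (D2) hold almost everywhere by the Borel--Cantelli lemma. We prove the same for (D3).

Fix distinct $k_1,\dots,k_{2d+1}$. As a function of $\omega\in\T^{b\times d}$, the determinant $\cD$ is a trigonometric polynomial with integer coefficients and at most $n_0=(2d+1)!$ terms.

It is not identically zero. To see this, choose $v\in\Z^b$ such that the integers $n_j=k_j\cdot v$ are distinct, and let the $l$-th column of $\omega$ be $s_lv$. With $z_l=e^{\im s_l}$, the rows become $(1,z_1^{n_j},z_1^{-n_j},\dots,z_d^{n_j},z_d^{-n_j})$. The lexicographically largest monomial in the determinant comes from exactly one permutation. This permutation assigns the largest and the smallest $n_j$ to the two $z_1$-columns, the next two extreme values to the $z_2$-columns, and so on.

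We use the following estimate of Lawton \cite{La}. If $P$ is a monic polynomial with at most $n_0$ non-zero coefficients and $0<\delta<1$, then
$$\mathrm{mes}\{s\in\T:|P(e^{\im s})|\le\delta\}\le C(n_0)\,\delta^{1/n_0}.$$
Choose an integer matrix $Z$ that separates the exponents occurring in $\cD$. On each line $s\mapsto\omega+sZ$, the function $\cD$ is a Laurent polynomial in $e^{\im s}$ whose leading coefficient has modulus at least $1$. By Fubini's theorem,
$$\mathrm{mes}\{\omega:|\cD|\le\delta\}\le C\delta^{1/n_0}.$$
Take $\delta=(2\max_j|k_j|)^{-\tau'}$ with $\tau'>n_0b(2d+1)$. These measures are then summable over all tuples. The Borel--Cantelli lemma gives (D3) almost everywhere.

\section{A counting lemma}\label{appB}

Here $b=1$. The complexity of a semi-algebraic set is the sum of the degrees of the polynomials defining it. Separation of the orbit alone would give the next lemma with any $\beta_2<1/d$, which just fails to be enough for $\sigma=1$. We gain a small power by the determinant method of Bombieri and Pila \cite{BP}.

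\begin{Lemma}\label{count}
There are $\beta_2\in(1/d,1)$ and $\epsilon_0>0$, depending only on $d$, such that the following holds for all large $R$. If $\cB\subset[0,2\pi]^d$ is semi-algebraic, of complexity at most $R^{\epsilon_0}$ and of measure at most $R^{-3}$, then for every $x$
$$\#\{k\in\Z:\ |k|\le R,\ x+k\omega\in\cB\bmod2\pi\Z^d\}\le R^{1-\beta_2}.$$
\end{Lemma}

\begin{proof}
Fix $\varkappa$ with $d/(d^2+1)<\varkappa<1/d$. Put $\rho=R^{-\varkappa}$ and $\bar\omega=\omega/2\pi$.

The set $\cB$ contains no ball of radius $\rho^2$. So it lies within $\rho^2$ of its boundary, which is contained in a semi-algebraic set of dimension at most $d-1$ and complexity at most $R^{C\epsilon_0}$. We use the Yomdin--Gromov theorem with polynomial bounds \cite{BN}. It states that a semi-algebraic subset of $[0,1]^d$ of dimension at most $d-1$ is covered by the images of maps $(0,1)^{d-1}\to\R^d$ of $C^2$ norm at most $1$, whose number is polynomial in the complexity.

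Subdivide the domains of these maps into cubes of side $\rho$. We see that $\cB$ is covered by $R^{C\epsilon_0}\rho^{1-d}$ sets, each of diameter $O(\rho)$ and each within $O(\rho^2)$ of a hyperplane.

Fix one of these sets. The differences between one visit of the orbit to it and all the visits give distinct vectors $(k,n)\in\Z\times\Z^d$. For each of them $|k|\le2R$, and $k\bar\omega-n$ has length $O(\rho)$ and lies within $O(\rho^2)$ of a fixed linear hyperplane. So any $d$ of these vectors satisfy
$$|\det(k_i\bar\omega-n_i)_{1\le i\le d}|\le C\rho^{d+1}.$$
This determinant equals $a_0+a\cdot\bar\omega$, where the integers $a_0,a_1,\dots,a_d$ are, up to sign, the maximal minors of the matrix with rows $(k_i,n_i)$. For $l\ge1$ the minor $a_l$ contains the column $(k_i)$. Subtracting multiples of this column from the others shows that $|a|\le CR\rho^{d-1}$.

If the $d$ vectors were linearly independent, then $(a_0,a)\ne0$, and (D2) would give
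$$|a_0+a\cdot\bar\omega|\ge R^{-o(1)}(R\rho^{d-1})^{-d}.$$
Since $\varkappa(d^2+1)>d$, this contradicts the upper bound for large $R$. So all our vectors lie in a subspace of dimension at most $d-1$.

In the norm $\max(|k|/R,\ |k\bar\omega-n|/\rho)$, our vectors have length $O(1)$. Suppose that a non-zero integer vector has length $\vartheta\le1$. Then $k\ne0$, and (D1) gives $\vartheta\rho\ge R^{-o(1)}(\vartheta R)^{-1/d}$. This means that
$$\vartheta\ge R^{-o(1)}(\rho R^{1/d})^{-d/(d+1)}.$$
By a packing argument in dimension $d-1$, the number of visits to our set is at most $R^{o(1)}(\rho R^{1/d})^{d(d-1)/(d+1)}$.

Summing over the covering, the total number of visits is at most
$$R^{C\epsilon_0+o(1)}\,R^{(1+\varkappa)\frac{d-1}{d+1}}.$$
Since $\varkappa<1/d$ and $d\ge2$, we have $(1+\varkappa)\frac{d-1}{d+1}<1-\frac1d$. The lemma follows for small $\epsilon_0$.
\end{proof}

\end{document}
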